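\documentclass[10pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corol}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\sO}{{}^*\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
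\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sym}{Sym}

\title[Central zeros and Selmer groups]{Central zeros and Selmer groups for Hilbert modular forms and unitary groups at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Bloch-Kato Selmer group of a conjugate self-dual cuspidal representation of $GL_n$ over a CM field is non zero whenever its $L$-function vanishes at the central point. We assume a gap in the Hodge-Tate weights, an irreducibility condition and a parity condition. The CM field, the prime $p$, the local components at $p$ and the residual representation are arbitrary. The theorem covers all non-CM Hilbert newforms with trivial central character and weights at least four. The proof studies Gan-Gross-Prasad periods of a non-tempered form on a definite unitary group at Taylor-Wiles level.
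\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Let $F$ be a totally real field and $K/F$ a CM extension. According to Bloch and Kato \cite{BK}, the $L$-function over $K$ of a Hilbert modular form should vanish at the central point exactly when the corresponding Selmer group is non zero. Euler systems address one of the two implications. For the other one must produce a Selmer class out of the vanishing of an $L$-value.

In Tamiozzo's work \cite{Tam} a mod $p$ form of this second implication, analogous to Ribet's theorem \cite{Rib}, is the input needed to turn upper bounds into the Bloch-Kato formula. The case of root number $-1$ is the \emph{sign conjecture}, to which he reduces the parity conjecture. Over a general totally real field the implication has been approached through the Iwasawa main conjecture at ordinary primes \cite{Wan15}.

\subsection{} We prove it here, with characteristic zero coefficients, at every prime and in every rank, under a condition on the weights. Let $\Pi$ be a cuspidal automorphic representation of $GL_n(\A_K)$ with $\Pi^c\simeq\Pi^\vee$. Suppose that its parameter at each infinite place $v$ is
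\[
z\longmapsto\bigoplus_{j=1}^n(z/\bar z)^{a_{v,j}},\qquad a_{v,1}>\dots>a_{v,n},\quad a_{v,j}\in\tfrac12+\Z,
\]
and let $r_v$ be the number of positive $a_{v,j}$. Fix a prime $p$ and an isomorphism $\C\simeq\bar\Q_p$. Let $V$ be the $p$-adic representation of the absolute Galois group $\Gamma_K$ such that $L(V,s)=L(\Pi,s+\frac12)$. It is pure of weight $-1$, and $V^c\simeq V^*(1)$.

\begin{teo}\label{main}
Assume that
\begin{enumerate}
\item $a_{v,j}\neq\pm\frac12$ for all $v$ and $j$;
\item the restriction of $V$ to $\Gamma_{K(\mu_{p^\infty})}$ is absolutely irreducible;
\item $n$ is odd, or $\sum_{v\mid\infty}(r_v-\frac n2)$ is even, or $\Pi$ is square integrable at a finite place which is not split in $K/F$.
\end{enumerate}
If $L(\Pi,\frac12)=0$ then $H^1_f(K,V)\neq0$.
\end{teo}

In particular the sign conjecture holds for $V$. For Hilbert modular forms conditions (2) and (3) come for free.

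\begin{corol}\label{hilb}
Let $f$ be a non-CM Hilbert newform over $F$ with trivial central character, all of whose weights are at least $4$. Let $p$ be any prime, $V(f)$ the self-dual $p$-adic representation attached to $f$, and $\omega$ a ring class character of $K$. If the central value of $L(f_K\otimes\omega,s)$ is zero, then
\[
H^1_f(K,V(f)\otimes\omega)\neq0.
\]
The same holds for $\Sym^{2m-1}V(f)(1-m)\otimes\omega$ and its $L$-function, for every $m\geq1$.
\end{corol}

\subsection{} Results of this kind go back to Skinner-Urban \cite{SU} and, for root number $-1$, to Bella\"iche-Chenevier \cite{BC}. Both work over an imaginary quadratic field in which $p$ splits, and deform a form of finite slope in an eigenvariety. Condition (1) already appears there. Hernandez \cite{Her} treated Hecke characters at inert primes, and Wan \cite{Wan19} treated unitary groups over totally real fields at ordinary primes. For Hilbert modular forms of root number $-1$ there are also Nekov\'a\v r's parity theorems \cite{Nek}.

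More is known for $GL_2$ over $\Q$. Kato's main conjecture has been proved at many non-ordinary primes \cite{CLW}, and a converse theorem for elliptic curves at every prime has been announced by OpenAI \cite{OA} (see \cite{BT}). To our knowledge Corollary \ref{hilb} is new at non-ordinary primes when $F\neq\Q$ and the root number is $1$, and no earlier result in general rank allows arbitrary components at $p$.

\subsection{} Let us say what we do not obtain. Condition (1) excludes forms of weight two twisted by characters of finite order, which are those considered in \cite{Tam}. Our argument also needs the $L$-value to be zero, rather than divisible by $p$. So it does not verify the criterion of \emph{loc.\ cit.}; it proves the characteristic zero analogue of that criterion in higher weight and in any rank.

\subsection{} Here is an outline of the proof. A theta lift gives a form $\varphi$ on a definite unitary group in $n+2$ variables, with Galois representation $V\oplus1\oplus\epsilon$, where $\epsilon$ is the cyclotomic character. At a Taylor-Wiles prime, $\varphi$ is congruent modulo a high power of $p$ to a combination of forms with non trivial nebentypus. Ribet's method turns such a congruence into a class in $H^1_f(K,V)$, unless one of two things happens.

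First, all the congruent forms could be endoscopic, with Galois representation containing $V$. Over $\Q$ one usually excludes this using $H^1_f(\Q,\Q_p(1))=0$, an argument which fails once $F$ has units of infinite order. We use a period instead. There is a Gan-Gross-Prasad period which is non zero on $\varphi$, but which vanishes on all these endoscopic forms if $L(\Pi,\frac12)=0$. This is the only use made of the $L$-value.

Second, the congruence could come from $H^1_f(K,V(-1))$. We prove that this group is zero (Theorem \ref{noncentral}). Twisting $\Pi$ by tamely ramified characters, we show that a power series interpolating $L(\Pi\otimes\xi,\frac32)$ divides a Fitting ideal. If the Selmer group were non zero, we could choose the auxiliary primes so that their Euler factors contradict this divisibility.

The weight and the level at $p$ never vary. This is why nothing is assumed at $p$.

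\subsection{} The non-tempered point and the generalised matrix algebras are taken from \cite{BC}. Taylor-Wiles primes are used in characteristic zero as in \cite{NT1}, \cite{Tho}, and ultraproducts of Selmer groups appear in \cite{Swe}. Deforming along tame anticyclotomic characters which are trivial at $p$ is the main idea of \cite{OA}, where theta lifts with the same parameter as ours are used on $U(3,1)$. Proposition \ref{tau} uses the Burger-Sarnak principle, as in \cite{HL}.

\subsection{Structure of the paper} Section 2 constructs the theta lift and the period. Section 3 contains the three statements relating them to $L$-values. Section 4 collects facts on Selmer groups and Galois images, and section 5 sets up Ribet's method. Section 6 proves the vanishing of $H^1_f(K,V(-1))$, and section 7 proves the main theorem.

\subsection{Notation and conventions} Conditions (1), (2), (3) are in force throughout. We put $N=n+2$ and fix a complex conjugation $c\in\Gamma_F$. Frobenius elements $Fr_v$ are geometric, and correspond to uniformisers. We let $E/\Q_p$ be a large enough finite extension, with ring of integers $\Oo$.

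A family of complex numbers is called \emph{bounded} if it is $p$-adically bounded. It has \emph{bounded valuation} if the family of inverses is bounded as well. We fix a non-principal ultrafilter on the positive integers. The words ``almost all $i$'' and the ultraproduct sign $\prod^*$ refer to it.

\section{Automorphic forms on definite unitary groups}

\subsection{Parameters}\label{param} Fix a unitary Hecke character $\chi$ of $K$. We take $\chi=1$ if $n$ is even, and let $\chi$ extend the quadratic character of $K/F$ if $n$ is odd. Let $\pi$ be a discrete automorphic representation of a unitary group for $K/F$, in any number of variables. Its \emph{parameter} $\psi(\pi)$ is the twist by $\chi^{-1}$ of its standard base change. This is a formal sum $\boxplus_j\Pi_j\boxtimes S_{d_j}$ with $\Pi_j$ cuspidal, called \emph{generic} if every $d_j$ is $1$. At split places we identify unitary groups with general linear groups, and absorb the twist by $\chi\circ\det$.

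We use two consequences of the endoscopic classification \cite{Mok}, \cite{KMSW}, \cite{CZ}, whose remaining inputs are supplied by the preprints \cite{AGIKMS}, \cite{HD}.
\begin{enumerate}
\item In $n$ variables, the discrete spectrum with parameter $\Pi$ is the multiplicity free sum of all $\otimes\pi_v$, with $\pi_v$ in the local $L$-packets. These packets are finite and tempered.
\item For totally definite groups, $\psi(\pi)$ is compatible with $\pi_v$ at split places and at unramified places. At any finite place, the restriction of $\psi(\pi)_v$ to inertia depends only on the Bernstein component of $\pi_v$ (see \cite{Moe} for non-generic parameters).
\end{enumerate}

\subsection{Galois representations} Let $\Theta'$ be an irreducible automorphic representation of a totally definite group in $N$ variables. There is a semisimple representation $r(\Theta')$ of $\Gamma_K$ whose Frobenius eigenvalues are the Satake parameters of $\psi(\Theta')$ times $N(v)^{-1/2}$. It satisfies $r^c\simeq r^*(1)$ and is de Rham at $p$, with Hodge-Tate weights determined by $\Theta'_\infty$.

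Each $\Pi_j$ gives a compatible system, which is pure and compatible with the local Langlands correspondence at all places \cite{Car1}, \cite{Car2}. This system has irreducible members in infinitely many residue characteristics \cite[Theorem D]{PT}.

\subsection{Theta lifts} Let $\mathsf V$ be a skew-Hermitian space of dimension $n$, and $\mathsf W$ a totally definite Hermitian space of dimension $N$. Let $\Omega$ be the Weil representation of $U(\mathsf V)\times U(\mathsf W)$, with both splitting characters equal to $\chi$. At a split place it acts on Schwartz functions on $n\times N$ matrices by
\[
\Omega(g,h)\Phi(x)=|\det g|^{N/2}|\det h|^{n/2}\Phi({}^tgxh).
\]
For $f$ in a tempered cuspidal representation $\pi$ of $U(\mathsf V)$, put $\theta(f,\Phi)(h)=\int\theta(g,h,\Phi)\overline{f(g)}dg$. The Rallis inner product formula \cite{Li92}, \cite{Ich} reads
\begin{equation}\label{rallis}
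\langle\theta(f,\Phi),\theta(f',\Phi')\rangle=\prod_v\int_{U(\mathsf V_v)}\langle\Omega(g)\Phi_v,\Phi'_v\rangle\overline{\langle\pi_v(g)f_v,f'_v\rangle}dg.
\end{equation}
The integrals and the product converge absolutely. An unramified factor equals $L(\psi(\pi)_v,\frac32)$ times a constant independent of $\pi$. At a split place this constant is the volume of the set of integral $x$ whose reduction has rank $n$. A local integral is non zero for some data exactly when the local theta lift is non zero. This is \cite[\S11]{GQT} at finite places, and Schur orthogonality at infinite places.

\begin{prop}\label{theta}
There are a totally definite $\mathsf W$ and an irreducible automorphic representation $\Theta$ of $G=U(\mathsf W)$ with parameter $\Pi\boxplus S_2$, which is the theta lift of a cuspidal representation with parameter $\Pi$.
\end{prop}

\begin{proof}
Let $v\mid\infty$. By condition (1) the numbers $a_{v,j}$ and $\pm\frac12$ are distinct, so they define a representation of the compact group $U(N)$. This representation is the theta lift of a holomorphic discrete series of $U(r_v,n-r_v)$ with parameter $\Pi_v$ \cite{KV}, \cite{Li90}. By condition (3) there is a space $\mathsf V$ with these signatures for which all local packets of $\Pi$ are non empty. By \ref{param}(1) we get a discrete automorphic representation $\pi$ of $U(\mathsf V)$ with these components at infinity. It is cuspidal, since $\pi_\infty$ is tempered.

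At a non-split finite place, the first occurrence indices of $\pi_v$ in the two Witt towers add up to $2n+2$ \cite{SZ}. Hence $\pi_v$ has a non zero lift to at least one of the two spaces of dimension $N$. If $v$ is inert and $\pi_v$ is unramified, then $\pi_v$, being tempered, has no lift in dimension $n-2$. It therefore has a non zero lift to both spaces. We can thus choose a global definite $\mathsf W$ for which all local lifts are non zero. The global lift is non zero by \eqref{rallis}. It is irreducible by Howe duality, and its parameter is read off at the unramified places.
\end{proof}

Let $H\subset G$ be the unitary group of a hyperplane of $\mathsf W$.

\begin{prop}\label{tau}
There are an irreducible automorphic representation $\tau$ of $H$, and forms $\varphi\in\Theta$ and $\varphi_\tau\in\tau$, such that $\int_{H(F)\backslash H(\A_F)}\varphi\bar\varphi_\tau\neq0$ and $\psi(\tau)=1\boxplus\tau_0$ is generic.
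\end{prop}

\begin{proof}
Choose distinct primes $\ell_1,\dots,\ell_n\neq p$. Let $v_0\nmid p$ be a split place at which all our data are unramified, and whose residue field $k$ carries characters $\mu_j:k^\times\to\C^\times$ of order $\ell_j$. The vectors of $\Theta_{v_0}=\Pi_{v_0}\times1_{GL_2}$ fixed by the first congruence subgroup are the functions on pairs
\[
(\text{a surjection }x:k^N\to k^n,\ \text{a full flag in }k^n)
\]
modulo $GL_n(k)$. Write $x=(x',y)$, where $y$ is the last column. Take for $x'$ the quotient of $k^{n+1}$ by the line fixed by a Borel subgroup of $H(k)$. An element $h$ of this Borel subgroup induces a triangular matrix $\bar h$ on $k^n$. Take the opposite flag and $y={}^t(1,\dots,1)$. If $h$ fixes this pair then $\bar h=1$. By Frobenius reciprocity, $\Theta_{v_0}$ contains a vector on which an Iwahori subgroup of $H$ acts by $\prod\mu_j(\bar h_{jj})$.

Take a non zero form in $\Theta$ with this component at $v_0$. As $G(F)$ is dense in $G(F_{v_0})$, some translate $\varphi$ of it by $G(\A_F^{v_0})$ is non zero at the identity. Let $\tau$ be a constituent of the restriction of $\varphi$ to $H$. By \cite{Roc}, inertia at $v_0$ acts on $\psi(\tau)$ through $1,\mu_1,\dots,\mu_n$. These characters are distinct, so $\psi(\tau)$ is generic.

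At a split place $v$, the representation $\tau_v$ is a quotient of the Schwartz space of $n\times(n+1)$ matrices. If it is unramified, it therefore has $1$ among its Satake parameters \cite[Chapitre 5]{MVW}. Let $R$ be any member of the compatible system attached to $\psi(\tau)$, of residue characteristic prime to $v_0$. By Chebotarev's theorem every $R(h)$ has the eigenvalue $1$. In a suitable basis $e_0,\dots,e_n$, the image of inertia at $v_0$ consists of all $\mathrm{diag}(1,z_1,\dots,z_n)$ with $z_j^{\ell_j}=1$. The polynomial
\[
\det\big(R(h)\,\mathrm{diag}(1,z_1,\dots,z_n)-1\big)
\]
has degree at most one in each $z_j$ and vanishes at all these points, so it is zero. Putting $z_j=0$ gives $R(h)_{00}=1$ for all $h$. Exactly one cuspidal constituent of $\psi(\tau)$ contributes $e_0$. Choosing $R$ so that the corresponding summand is irreducible, we see that this summand is trivial.
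\end{proof}

We write $\ell(\varphi')=\int_{H(F)\backslash H(\A_F)}\varphi'\bar\varphi_\tau$. Let $R_\tau$ be the $n$-dimensional $p$-adic representation of weight zero attached to $\tau_0$. For an unramified prime $\q$ of $K$ put
\[
E_\q=\det(1-N(\q)^{-1}Fr_\q\mid R_\tau).
\]
Its complex conjugate is $E_{\bar\q}$.

\subsection{Integral structures} Fix a finite set $S$ of places of $F$, containing $v_0$ and the places above $2p\infty$, outside of which all the above data are unramified. We also require that the primes of $K$ above $S$ generate the class group. Fix a neat level $U$, hyperspecial outside $S$, which fixes $\varphi$.

All forms on $G$ below are $\Theta_\infty$-isotypic, and have level $U'\subset U$ with $U'_S=U_S$. Viewing them as algebraic modular forms with values in a fixed lattice gives an $\Oo$-structure $M(U')$. Let $h_1,\dots,h_l$ represent $G(F)\backslash G(\A_{F,f})/U$. A family of forms of varying level is \emph{bounded}, that is, has bounded denominators, exactly when the functions $h_\infty\mapsto\varphi'(h_\infty h_jk)$, for $k\in U^S$, have bounded coordinates in a fixed basis of matrix coefficients of $\Theta_\infty$. In particular $\ell$ is bounded on bounded families of forms invariant under $U^S\cap H$.

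At split unramified places we use the Hecke operators whose eigenvalues are the coefficients of the characteristic polynomial of Frobenius on $r(\Theta')$. They are $\Oo^\times$-multiples of the usual ones, so they preserve $M(U')$.

\subsection{Auxiliary levels}\label{levels} Let $i\geq1$, $\Delta=\Z/p^i$ and $\Lambda=\Oo[\Delta]$. Let $Q$ be a set of primes $q\notin S$ of $F$ which split as $\q\bar\q$ in $K$ and satisfy $N(q)\equiv1\bmod p^i$. In all statements on boundedness, $i$ tends to infinity and $\#Q$ is fixed. We identify $G(F_q)$ with $GL_N(K_\q)$, so that $H$ is the upper left block $GL_{N-1}$. We need two kinds of subgroups $U_0(Q)\subset U$, each with a surjection onto $\Delta$.

\emph{Type I.} Here $Q=\{q\}$, and $U_0(Q)$ consists of the matrices which are block lower triangular modulo $\q$, with blocks of sizes $N-1,1$. The map to $\Delta$ is a character of the last diagonal entry.

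\emph{Type II.} Here the blocks have sizes $n,2$. We are given a character $\nu=\mu-\mu^c:\Gamma_K\to\Delta$, with $\mu$ unramified outside $Q$ and trivial at $S$, such that $\nu$ is totally ramified at every place above $Q$. The map to $\Delta$ is the sum over $q$ of $\nu_\q$ applied to the determinant of the first block. A character $\xi$ of $\Delta$ gives, through $\nu$, a Hecke character of $K$. This is the base change of a character of $U(1)$, and we denote both by $\xi$.

In both cases let $U_1(Q)$ be the kernel, and $M=M(U_1(Q))$. Since $U$ is neat, $M$ is a free $\Lambda$-module. We write $M\otimes\C=\oplus_\xi M_\xi$. Suppose that $\Theta'$ meets $M_\xi$, with $\xi\neq1$. By the theory of types \cite{Roc}, $\Theta'_\q$ is induced from $\pi_1\otimes\pi_2$. Here $\pi_2$ is unramified, and $\pi_1$ is the twist by $\xi$ of an unramified representation of $GL_1$ (type I) or $GL_n$ (type II). The $\xi$-eigenspace in $\Theta'_\q$ is a line. Thus inertia at $\q$ acts on $r(\Theta')$ as $\xi\oplus1^{N-1}$ in type I, and as $\xi^{\oplus n}\oplus1^2$ in type II.

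In type I we also have, for a uniformiser $\varpi$ of $K_\q$, the operator
\[
U_\q=N(\q)^{-N/2}\sum_{u\bmod\varpi}\begin{pmatrix}1_{N-1}&0\\u&\varpi\end{pmatrix}
\]
on $M$. It commutes with $\Delta$. Its eigenvalue on the above line is $N(\q)^{-1/2}\pi_1(\varpi)$. This is also the eigenvalue, on the ramified line of $r(\Theta')$, of a Frobenius lift corresponding to $\varpi$.

\section{Periods and special value formulas}

\begin{prop}\label{vanish}
Assume that $L(\Pi,\frac12)=0$. Let $\Theta'$ meet $M_\xi$, for a level of type I and $\xi\neq1$. If $V$ is a constituent of $r(\Theta')$, then $\ell$ vanishes on $\Theta'$.
\end{prop}

\begin{proof}
Write $r=r(\Theta')=V\oplus r_2$ and $\delta=\det r_2$. We first show that $r_2$ is automorphic. We have
\[
\wedge^2r\oplus\Sym^2V\simeq(r\otimes V)\oplus\delta.
\]
This is an identity between Satake parameters, so it holds in all members of the compatible systems. Exactly one cuspidal constituent of $\psi(\Theta')$ is ramified at $\q$; let $r_1$ be its Galois representation. Pass to a residue characteristic prime to $\q$ in which $r_1$ is irreducible. The character $\delta$ is ramified at $\q$, so it occurs in $r_1\otimes r$. Hence $r_1^*\otimes\delta$ occurs in $r$. Inertia at $\q$ has $\dim r_1-1$ non trivial eigenvalues on the former, and only one on the latter. Therefore $\dim r_1\leq2$.

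Return to the prime $p$. If $\dim r_1=1$, then $r_2$ is a sum of two de Rham characters. If $\dim r_1=2$, then $r_1$ is irreducible, since a cuspidal representation is not a sum of two Hecke characters. Being ramified at $\q$, it equals $r_2$. In both cases strong multiplicity one gives $\psi(\Theta')=\Pi\boxplus\Sigma$, with $\Sigma$ of rank two. This parameter is generic, because the two inertial characters of $\Sigma$ at $\q$ are distinct.

For generic parameters, a non zero period implies $L(\psi(\Theta')\times\psi(\tau)^\vee,\frac12)\neq0$ \cite[Theorem 1.1.5.1]{BPCZ}. This $L$-function is a product of factors which are holomorphic at $\frac12$, and one of them is $L(\Pi,s)$.
\end{proof}

\begin{prop}\label{period}
For a level of type I, put $P_\q(X)=\det(X-Fr_\q\mid V)$. Then
\[
\ell\big(U_\q^kP_\q(U_\q)\varphi\big)=E_\q\,\ell(\varphi)\qquad\text{for all }k\geq0.
\]
\end{prop}

\begin{proof}
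Let $Z_G=\sum_g(N(\q)^{-N/2}X)^{v_\q(\det g)}g$, the sum being over integral matrices in $GL_N(K_\q)$ modulo $GL_N(\Oo_{K_\q})$. Define $Z_H$ by the same formula, with the sum over $H(F_q)$. The matrices
\[
\begin{pmatrix}h&0\\u&\varpi^k\end{pmatrix},\qquad u\bmod\varpi^k,
\]
are representatives for the first sum when $h$ runs over representatives for the second. Hence $Z_G\varphi=Z_H\sum_kX^kU_\q^k\varphi$. By Tamagawa's formula, $Z_G$ acts on $\varphi$ by $\det(1-XFr_\q\mid V\oplus1\oplus\epsilon)^{-1}$. Similarly $Z_H$ acts on $\varphi_\tau$ by $\det(1-N(\q)^{-1}XFr_\q\mid1\oplus R_\tau)^{-1}$. When we apply $\ell$ the factor $1-N(\q)^{-1}X$ cancels, and we get
\[
\det(1-XFr_\q\mid V)\sum_{k\geq0}\ell(U_\q^k\varphi)X^k=\frac{\det(1-N(\q)^{-1}XFr_\q\mid R_\tau)}{1-X}\,\ell(\varphi).
\]
Now compare the coefficients of $X^{k+n}$.
\end{proof}

For levels of type II we need to know that theta functions have bounded denominators.

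\begin{lem}\label{thetanull}
Fix a point $Z$ of the Siegel upper half space of degree $m$, a multi-index $\alpha$ and an integer $k\geq0$. The numbers $\partial_z^\alpha\theta[a,b](Z,0)$, for characteristics $a,b\in p^{-k}\Z_{(p)}^m$, are bounded.
\end{lem}

\begin{proof}
The function $\theta=\theta[0,0](Z,\cdot)$ is a section of a symmetric line bundle $\mathcal N$ on $\C^m/(\Z^m+Z\Z^m)$. View this abelian variety over $\bar\Q_p$, and give $\mathcal N$ its canonical $p$-adic metric \cite[\S9.5]{BG}. Let $d$ be a common denominator of $a$ and $b$, with $v_p(d)\leq k$. Then $\theta[a,b](Z,dz)$ is a section of $[d]^*\mathcal N$. It is obtained from $[d]^*\theta$ by an element of finite order of the theta group. Every element of the theta group multiplies the canonical metric by a constant, so this one is an isometry. Hence our section has the same sup norm as $\theta$.

Fix a small $p$-adic polydisc around the origin, in logarithmic coordinates, and a trivialisation of $\mathcal N$ on it. The map $[d]$ is injective on this polydisc and shrinks it by a factor at most $p^k$. Cauchy's estimates then bound each Taylor coefficient of $\theta[a,b]$, independently of $a$ and $b$. Finally, the complex and $p$-adic coordinates and trivialisations differ by fixed formal power series.
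\end{proof}

\begin{prop}\label{kernel}
For levels of type II there are bounded families of elements $\cL\in\C[\Delta]$ and of $\C[\Delta]$-linear endomorphisms $\cK$ of $M\otimes\C$ with the following properties.
\begin{enumerate}
\item $\xi(\cL)=L^{S\cup Q}(\Pi\otimes\xi,\frac32)/L^S(\Pi,\frac32)$ for every $\xi$.
\item For $\xi\neq1$, the operator $\cK$ acts on $M_\xi$ as $\xi(\cL)$ times the projector onto the forms with parameter $(\Pi\otimes\xi)\boxplus S_2$.
\item Suppose that $E_\q$ and $E_{\bar\q}$ have bounded valuation for $q\in Q$. Then, in a $\Lambda$-basis of $M$, some matrix coefficient of $\cK$ has augmentation of bounded valuation.
\end{enumerate}
\end{prop}

\begin{proof}
By \ref{param}(1) there are finitely many pairs $(\mathsf V,\pi)$ which are unramified outside $S$, with $\pi$ cuspidal of parameter $\Pi$. Consider finite sums $y$ of data $\bar f\otimes\Phi_S$ for these pairs. Here $f\in\pi$ is spherical outside $S$. The function $\Phi_S$ is $U_S$-invariant and $\Theta_\infty$-isotypic, and lies in the Fock space at infinity. Using unramified Schwartz functions outside $S$ we get a lift $\theta(y)$ of level $U$.

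For $q\in Q$, write $n\times N$ matrices as $(x_1,x_2)$ with $x_1$ square. Let $\Phi_{q,\xi}$ be equal to $\xi_\q(\det x_1)$ if $x_1\in GL_n(\Oo_{K_\q})$ and $x_2\equiv0\bmod\q$, and to zero otherwise. Lifting $f\otimes\xi\circ\det$ with these functions at $Q$ gives a form $\theta_\xi(y)\in M_\xi$.

The integrand of \eqref{rallis} at $q$ is supported on $GL_n(\Oo_{K_\q})$, and is constant there. So the local integral is the volume of the support of $\Phi_{q,\xi}$. The set of integral matrices with reduction of rank $n$ is the disjoint union of $[U_q:U_0(Q)_q]$ translates of this support. The factors at $S$ do not depend on $\xi$. Lifts from different spaces $\mathsf V$ are orthogonal, since by \cite{SZ} they are not isomorphic. Giving volume one to $U_0(Q)$ on the left and to $U$ on the right, we obtain
\begin{equation}\label{gram}
\langle\theta_\xi(y),\theta_\xi(y')\rangle=\frac{L^{S\cup Q}(\Pi\otimes\xi,\frac32)}{L^S(\Pi,\frac32)}\langle\theta(y),\theta(y')\rangle.
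\end{equation}
Fix once and for all $y_j$ such that the $\theta(y_j)$ are an orthonormal basis of the space of all $\theta(y)$.

Let $\xi\neq1$. We claim that the $\theta_\xi(y_j)$ span the forms in $M_\xi$ with parameter $(\Pi\otimes\xi)\boxplus S_2$. Let $\Theta'$ have this parameter and meet $M_\xi$. Its partial $L$-function is that of $L(\Pi\otimes\xi,s)\zeta_K(s+\frac12)\zeta_K(s-\frac12)$, so its rightmost pole is at $\frac32$. This implies that $\Theta'$ is the theta lift of a cuspidal representation $\pi\otimes\xi\circ\det$ in $N-2$ variables (\cite[Theorem 10.1]{BMM}; see also \cite{Yam}). By the unramified theta correspondence and \cite{SZ}, $\pi$ belongs to one of our pairs. Outside $S$ the relevant local eigenspaces of $\Theta'$ are lines. Our test vectors span them, because their local integrals are non zero. With \eqref{gram} this proves the claim.

Replacing $\xi$ by the tautological character of $\Delta$ gives $\C[\Delta]$-valued forms $\boldsymbol\theta_j$ which specialise to the $\theta_\xi(y_j)$. Let us check that they are bounded. Multiply the theta kernel by the inverse of the tautological character of $\det g$. As functions of $g\in U(\mathsf V)$, the coefficients of the product lie in a fixed finite dimensional space of automorphic forms. On that space, the Petersson product with $f$ is a fixed linear combination of values at finitely many points. Moreover, up to factors which are $p$-integral, the coefficients of the Schwartz functions at $Q$ and their $U_q$-translates are sums of Heisenberg translates of the unramified vector. So we only have to bound the theta distribution on the prime-to-$p$ Heisenberg translates of finitely many fixed Schwartz functions. This is Lemma \ref{thetanull}.

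Put $\cL=\langle\boldsymbol\theta_1,\boldsymbol\theta_1\rangle$ and $\cK=\sum_j\langle\cdot,\boldsymbol\theta_j\rangle\boldsymbol\theta_j$. Here the $\C[\Delta]$-valued pairing is a sum over $G(F)\backslash G(\A_{F,f})/U_0(Q)$, and conjugation inverts $\Delta$. These families are bounded, and (1) and (2) follow from \eqref{gram}.

For (3), write $x=(x',y)$ with $y$ the last column. Consider the planes in the reduction modulo $\q$ which are not contained in the hyperplane defining $H$. Summing the corresponding $U_q$-translates of $\Phi_{q,1}$ gives the characteristic function of the integral $x$ for which $x'$ has reduction of rank $n$. By M\"obius inversion, this function is obtained from the unramified vector by a spherical Hecke operator of $GL_n$ acting on $x'$. By Howe's correspondence of Hecke algebras \cite[Chapitre 5]{MVW}, it is also obtained by a spherical Hecke operator of $H$. The eigenvalue of the latter on $\tau$ is $E_{\bar\q}$. Let $\ell'$ be the composite of these sums of translates with $\ell$. It is bounded on $M(U_0(Q))$, and
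\[
\sum_j\ell'(\theta_1(y_j))\overline{\ell'(\theta_1(y_j))}=\prod_{q\in Q}E_\q E_{\bar\q}\cdot\sum_j|\ell(\theta(y_j))|^2.
\]
The last sum is a constant, and it is non zero since $\ell(\varphi)\neq0$. Thus the kernel $\sum_j\theta_1(y_j)\otimes\overline{\theta_1(y_j)}$ of $\cK$ on $M(U_0(Q))$ is bounded away from zero.
\end{proof}

\section{Selmer groups}

\subsection{} We write $H^1_g$ for classes which are de Rham at $p$ and almost everywhere unramified. If $X^*(1)$ is pure of negative weight, then $H^1_g=H^1_f$ for $X$, locally at every finite place and hence globally \cite{BK}. This applies to $V$, to $W=V(-1)$, to $\End V$ and to $E(-1)$. A function on $\Gamma_K$ is \emph{polarised} if its linear extension is invariant under $g\mapsto g^\perp=\epsilon(g)\,cg^{-1}c$.

\begin{prop}\label{selmer}
\begin{enumerate}
\item $H^1_g(K,E)=H^1_g(K,E(-1))=0$.
\item A first order deformation of $V$ with polarised trace, whose class lies in $H^1_g(K,\End V)$, is trivial.
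\item $\dim H^1_f(K,W)=\dim H^1_f(K,W^*(1))$.
\end{enumerate}
\end{prop}

\begin{proof}
The first group in (1) vanishes because the class group is finite. Classes in the second are locally trivial everywhere. They vanish by Poitou-Tate duality and the finiteness of $K_2(\Oo_K)$ \cite{Tat}. Statement (2) is \cite[Theorem A]{Tho}, whose hypothesis is our condition (2).

By the duality formula of \cite{FPR}, the difference of the two dimensions in (3) is
\[
\sum_{v\mid p}\dim D_{dR,v}(W)/\mathrm{Fil}^0-n[F:\Q].
\]
At a pair of conjugate embeddings the Hodge filtration of $W$ jumps at the $2n$ integers $\pm a_{v,j}+\frac12$. By condition (1), exactly $n$ of these are negative.
\end{proof}

\subsection{}\label{gamma} Let $K_\infty$ be obtained from $K$ by adjoining all $p$-power roots of all $S$-units. It contains $\mu_{p^\infty}$, and the Galois group of $K_\infty/K(\mu_{p^\infty})$ embeds in a power of $\Z_p(1)$. Let $\gamma$ be an element of order prime to $p$ in an inertia group at $v_0$, generating its image under $R_\tau$. Then $\gamma\in\Gamma_{K_\infty}$ and $V(\gamma)=1$, while $R_\tau(\gamma)$ does not have the eigenvalue $1$.

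\begin{lem}\label{element}
There is $g\in\Gamma_{K_\infty}$, generating a pro-$p$ group, such that $\log V(g)$ is invertible and neither $V(g\gamma)$ nor $R_\tau(g\gamma)$ has the eigenvalue $1$.
\end{lem}

\begin{proof}
Let $\mathfrak g$ be the $\C_p$-span of the Lie algebra of the image of $V\oplus\epsilon$. It is reductive and contains the Sen operator \cite{Sen}. Choose a Cartan subalgebra containing that operator. Suppose that every element of $\ker d\epsilon$ is singular on $V$. Then some weight of $V$ is $k\,d\epsilon$, and evaluating on the Sen operator shows $k\in\Z$. So $\epsilon(h)^k$ is an eigenvalue of $V(h)$ for $h$ in an open subgroup. This is impossible, as $V$ has odd weight.

Hence the Lie algebra of $V(\Gamma_{K(\mu_{p^\infty})})$ contains an invertible element. This Lie algebra has weight zero, so it has no quotient $\Q_p(1)$. It therefore equals the Lie algebra of $V(\Gamma_{K_\infty})$. Exponentiate, take the pro-$p$ part of a lift, and raise it to a large $p$-power.
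\end{proof}

\begin{lem}\label{span}
Let $\Gamma'=\Gamma_{K_\infty}\cap\ker V\cap\ker R_\tau$. Let $X_1,\dots,X_k$ be pairwise non isomorphic representations among the Tate twists of $V$ and $V^c$, and let $B_j\subset H^1(K,X_j)$ be finite dimensional subspaces. The image of the evaluation homomorphism $\Gamma'\to\oplus_j\Hom(B_j,X_j)$ is Zariski dense.
\end{lem}

\begin{proof}
The group $\Gamma_K/\Gamma'$ is an extension of a $p$-adic Lie group with reductive Lie algebra by a subgroup of a power of $\Z_p(1)$. The $X_j$ are semisimple of odd weight, so $H^1(\Gamma_K/\Gamma',X_j)=0$. Thus $B_j$ injects into $\Hom(\Gamma',X_j)$. The $E$-span of the image is a $\Gamma_K$-submodule. If it were proper, then by Schur's lemma a non zero class in some $B_j$ would vanish on $\Gamma'$. Finally, an additive subgroup which spans a vector space of characteristic zero is Zariski dense.
\end{proof}

\subsection{Auxiliary primes}\label{aux} Let $\Gamma_{K,S}$ be the Galois group of the maximal extension of $K$ unramified outside $S$. Fix a cofinal sequence of finite quotients of it. We require that $V\bmod p^i$, and the action on the $p^i$-th roots of $S$-units, factor through the $i$-th quotient. A prime $q=\q\bar\q$ outside $S$ is \emph{adapted to $h\in\Gamma_{K_\infty}$ at level $i$} if a Frobenius element at $\q$ equals $h$ in the $i$-th quotient. Such primes exist by Chebotarev's theorem.

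For such a prime $N(q)\equiv1\bmod p^i$, and all $S$-units are $p^i$-th powers modulo $\q$. By class field theory there is a character $\mu_q:\Gamma_K\to\Z/p^i$ which is totally ramified at $\q$, unramified elsewhere and trivial at $S$. We put $\nu_q=\mu_q-\mu_q^c$.

Let $\phi_\q$ be a Frobenius lift as in the definition. Let $\sigma_\q$ be a generator of the $p$-part of tame inertia, sent by the tame character to the $i$-th member of a fixed basis of $\Z_p(1)$. We normalise $\mu_q(\sigma_\q)=1$, and put $\phi_{\bar\q}=c\phi_\q c$ and $\sigma_{\bar\q}=c\sigma_\q c$.

\section{Congruences and extensions}

\subsection{} Suppose given, for each $i$, a set $Q_i$ of primes adapted at level $i$, of cardinality independent of $i$. We label these sets, so that we can speak of a place $w$ of $K$ above $Q$.

Let $K'$ be the Galois closure over $F$ of the field cut out by the reduction of $V\oplus\epsilon$. Consider the maximal pro-$p$ extension of $K'$ which is unramified outside $S\cup Q_i$ and in which inertia at $Q_i$ has exponent dividing $p^i$. Let $\Gamma_i$ be its Galois group over $K$. By class field theory the number of topological generators of $\Gamma_i$ is bounded. The elements $\phi_w$ and $\sigma_w$ commute in $\Gamma_i$.

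By \ref{param}(2) there are a finite Galois extension $L/\Q_p$ and an integer $h$ with the following property. Every $r(\Theta')$ of our weight and level at $p$ becomes semistable over $L$ at all $v\mid p$, with Hodge-Tate weights in $[-h,h]$. Let $\mathfrak a_v\subset\Oo[[\Gamma_{K_v}]]$ be the annihilator of all local representations with this property. Conversely, a representation killed by $\mathfrak a_v$ has this property. Indeed, by compactness the finite quotients of a lattice in it are subquotients of such representations, and Liu's theorem \cite{Liu} applies.

Let $\cD_i$ be the quotient of $\Oo[[\Gamma_i]]$ by the closed two-sided ideal generated by the $\mathfrak a_v$. Put
\[
\cD={\prod}^*\cD_i,\qquad\sO={\prod}^*\Oo.
\]
Taking limits gives a map $\sO\to\Oo$. The representations $V,1,\epsilon$ give representations of $\cD$ over every $\sO[\frac1p]$-algebra.

Let $X_1,X_2$ be representations of $\cD$ over such an algebra, and $\cM$ a module over it. A \emph{derivation from $X_2$ to $X_1$ with values in $\cM$} is an $\sO$-linear map
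\[
\partial:\cD\to\Hom(X_2,X_1)\otimes\cM,\qquad\partial(dd')=X_1(d)\partial(d')+\partial(d)X_2(d').
\]
Derivations modulo inner ones classify extensions.

\begin{lem}\label{deriv}
Let $X_1,X_2\in\{V,1,\epsilon\}$.
\begin{enumerate}
\item A derivation with values in $E$ which vanishes on every $\sigma_w$ comes from an extension with class in $H^1_g(K,\Hom(X_2,X_1))$.
\item Let $\partial$ be a derivation from $\epsilon$ to $V$, with values in a module killed by $(p^i)_i\in\sO$. For every cocycle $z$ with class in $H^1_f(K,W^*(1))$ we have
\[
\sum_{q\in Q}\big(\langle z(\phi_\q),\partial(\sigma_\q)\rangle-\langle z(\phi_{\bar\q}),\partial(\sigma_{\bar\q})\rangle\big)=0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Fix lattices in $X_1$ and $X_2$, and let $J_i\subset\cD_i$ be the annihilator of $X_1\oplus X_2$. The algebra $\cD_i$ has boundedly many topological generators, and $\cD_i/J_i$ has bounded rank. So $J_i$ has boundedly many generators as a left ideal. It follows that, for each $k$, the $\Oo$-module $\cD_i/J_i^k$ has boundedly many generators, and $(\prod^*J_i)^k=\prod^*J_i^k$.

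Derivations factor through $\cD_i/J_i^2$. Hence they are represented by an $\Oo$-module $\cX_i$ with a presentation of bounded size, and derivations of $\cD$ are represented by $\prod^*\cX_i$.

In (1), after scaling we have a map $\prod^*\cX_i\to\Oo$. Modulo $p^k$ it is given by cocycles on $\Gamma_i$ which, for almost all $i$, factor through $\Gamma_{K,S}$. There are finitely many such cocycles, so almost all of them coincide. As $k$ varies they define a continuous extension of $\Gamma_{K,S}$-modules. It is killed by the $\mathfrak a_v$, hence de Rham.

For (2), apply global reciprocity to the cup product of $z$ with the universal cocycle, with coefficients in $\cX_i/p^i$. The local terms at $Q$ are those in the statement, up to a common sign. We claim that the other terms vanish after multiplying $z$ by a fixed power of $p$. Outside $S\cup Q$ both classes are unramified. At $v\in S$ prime to $p$, the class of $z$ is locally torsion by purity. At $v\mid p$, the term is the image of a fixed element of the finitely generated module representing derivations of $\Oo[[\Gamma_{K_v}]]/\mathfrak a_v$. Every map from this module to $\Oo$ gives a class in $H^1_g(K_v,W)=H^1_f(K_v,W)$, which is orthogonal to $z$. So that element is torsion.
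\end{proof}

\subsection{}\label{setup} Suppose now given, for each $i$, a finite family $\mathcal P_i$ of $N$-dimensional semisimple representations of $\cD_i$ over $\bar\Q_p$, satisfying $r^c\simeq r^*(1)$. Let $\T_i\subset\prod_{\mathcal P_i}\bar\Z_p$ be a finite $\Oo$-algebra containing the coefficients of the characteristic polynomials of all elements of $\Gamma_i$. Put $\T=\prod^*\T_i$, and let $T:\cD\to\T$ be the trace. Assume given a map of $\sO$-algebras
\[
x:\T\to\Oo\qquad\text{with}\qquad x\circ T=\tr(V\oplus1\oplus\epsilon).
\]
Let $A$ be the henselisation of the local ring of $\T$ at $\ker x$. It is reduced and flat over $\T$, with residue field $E$. It need not be noetherian.

Let $\cR_i\subset\prod_{\mathcal P_i}M_N(\bar\Q_p)$ be the $\T_i$-algebra generated by $\Gamma_i$. By Shirshov's height theorem it is spanned by boundedly many words in the generators of $\Gamma_i$. This remains true if we add to the family one representation over $\T_i$ of fixed dimension. We refer to these two facts as \emph{bounded generation}. In particular $\cR=(\prod^*\cR_i)\otimes_\T A$ is a finite Cayley-Hamilton $A$-algebra, and it is residually multiplicity free.

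By \cite[Theorem 1.4.4]{BC}, $\cR$ is a generalised matrix algebra with rows and columns indexed by $V,1,\epsilon$. Let $\cA_{jk}$ be its structural modules, which are finitely generated, and $a_{jk}(d)$ the blocks of $d\in\cD$. For $j\neq k$ the ideal $\cA_{jk}\cA_{kj}$ is proper. We need two further properties.
\begin{enumerate}
\item Let $\{j,k,l\}=\{V,1,\epsilon\}$. Composing $a_{jk}$ with a non zero map $\cA_{jk}/\cA_{jl}\cA_{lk}\to E$ gives a derivation from $k$ to $j$ which is not inner \cite[Theorem 1.5.5]{BC}.
\item The anti-involution $\perp$ acts on $\cR$, preserves $T$, and exchanges $1$ and $\epsilon$. Hence $\cA_{V1}\cA_{1V}=\cA_{V\epsilon}\cA_{\epsilon V}$ \cite[\S1.8]{BC}. Call this ideal $\mathfrak r$. Modulo $\mathfrak r$, the block $\rho=a_{VV}$ is a representation with polarised trace, and $T-\tr\rho$ is a pseudocharacter of dimension two \cite[Proposition 1.5.1]{BC}.
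\end{enumerate}

\begin{lem}\label{rigid}
Let $A'\neq0$ be a quotient of $A$ and let $X\in\{V,1,\epsilon\}$. Let $\rho_1,\rho_2$ be representations of $\cD$ over $A'$ lifting $X$. Assume that $\rho_1$ factors through $\cR$, that $\rho_2$ comes from representations over the $\T_i$, and that each $\sigma_w$ acts on both by the same scalar. If $X=V$, assume also that both traces are polarised. Then $\tr\rho_1=\tr\rho_2$.
\end{lem}

\begin{proof}
Let $I'$ be the ideal generated by the values of $\tr\rho_1-\tr\rho_2$. It is finitely generated, by bounded generation. As $X$ is absolutely irreducible, after conjugation we have $\rho_1\equiv\rho_2\bmod I'$. Apply an $A'$-linear map $I'\to E$ to $\rho_1-\rho_2$. The result is a derivation from $X$ to $X$ vanishing on the $\sigma_w$. It is inner by Lemma \ref{deriv}(1) and Proposition \ref{selmer}, so its trace is zero. Hence the linear map is zero, and $I'=0$ by Nakayama's lemma.
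\end{proof}

\section{The non-central Selmer group}

\begin{teo}\label{noncentral}
We have $H^1_f(K,V(-1))=0$.
\end{teo}

\subsection{} The proof occupies this section. Put $B=H^1_f(K,W)$ and $B'=H^1_f(K,W^*(1))$. Suppose that their common dimension $b$ is positive, and put $m=2nb$.

If $V\simeq V^c$ we extend $V$ to $\Gamma_F$. Then $c$ acts on $B$ and $B'$, and we put $j=|\dim B^+-\dim B'^-|$. Otherwise we put $j=0$.

Let $g$ be as in Lemma \ref{element}. On $W^{2b}=(W\oplus W)^b$ consider the invertible block diagonal operators
\[
\cE=(\log V(g),\log V(cgc))^{\oplus b},\qquad\cS=(1,-1)^{\oplus b}.
\]
For $u_1,\dots,u_b\in\Gamma'$, let $L:B\to W^{2b}$ be evaluation at the pairs $(u_k,cu_kc)$. Let $L':W^{2b}\to B'^*$ be the transpose of the same map for $B'$.

\begin{lem}\label{choice}
The $u_k$ can be chosen so that the coefficient of $s^j$ in
\[
P(s)=\det(\cE+s\cS)\det\big(L'(\cE+s\cS)^{-1}L\big)
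\]
is non zero.
\end{lem}

\begin{proof}
This coefficient is a polynomial in the values of the cocycles. By Lemma \ref{span} we may prescribe freely their values at the $u_k$, and also those at the $cu_kc$ if $V\not\simeq V^c$. In the latter case it is clear that we can achieve $P(0)\neq0$.

Let $V\simeq V^c$. Choose bases of eigenvectors $\beta_k$ of $B$ and $z_k$ of $B'$, such that $\beta_k$ and $z_k$ have the same sign for exactly $j$ indices. Prescribe $\beta_l(u_k)=z_l(u_k)=0$ for $l\neq k$. Then $L'(\cE+s\cS)^{-1}L$ is diagonal. Put $\cE_0=\log V(g)$. Since $c$ acts by $-1$ on $E(1)$, the $k$-th entry is
\[
\big\langle z_k(u_k),\big((\cE_0+s)^{-1}\mp(\cE_0-s)^{-1}\big)\beta_k(u_k)\big\rangle,
\]
with the upper sign if the two signs agree. For suitable values this vanishes at $s=0$ to order one if the signs agree, and to order zero otherwise.
\end{proof}

\subsection{The auxiliary primes} Put $e_i=p^{\lfloor\sqrt i\rfloor}$. Choose $Q_i=\{q_0,\dots,q_b\}$ with $q_0$ adapted to $g\gamma$, and $q_k$ adapted to $g^{e_i}\gamma u_k$ for $k\geq1$. As $\nu_{q_0}$ is totally ramified at $\q_0$, we may also require $\nu_{q_0}(\phi_{\q_k})=1$ for $k\geq1$. We use the level of type II attached to
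\[
\nu=\nu_{q_0}+a(\nu_{q_1}+\dots+\nu_{q_b}),
\]
where the integer $a$, prime to $p$, is chosen below. The matrices $R_\tau(\phi_\q)$ converge to $R_\tau(g\gamma)$ or to $R_\tau(\gamma)$. Hence the hypothesis of Proposition \ref{kernel}(3) holds.

Let $e=(e_i)\in\sO$, and let $\cV$ be the quotient of $\sO[\frac1p]$ by $\bigcap_k(e^k)$. It is a henselian valuation ring with residue field $E$. In it $e$ is a non zero non-unit, and $(p^i)_i=0$. Define $\bar\cV\supset\cV$ in the same way from $\bar\Z_p$. The rule $[\delta]\mapsto\exp(\delta t)$, applied coefficient by coefficient, gives a homomorphism
\[
{\prod}^*\Lambda_i\longrightarrow\cV[[t]].
\]
Bounded families in $\C[\Delta_i]$ similarly give elements of $\bar\cV[[t]]$. By the \emph{leading coefficient} of a power series we mean its first non zero coefficient.

Let $V_t$ be the representation of $\cD$ over $\cV[[t]]$ obtained by twisting $V$ by the tautological character. On the sum of the copies of $V$ indexed by the places above $q_1,\dots,q_b$, the $\phi_w$ act by $1+e\cE$ modulo $e^2$. By Proposition \ref{kernel}(1),
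\begin{equation}\label{Lzero}
\cL(0)=\prod_w\det(1-N(w)^{-1}\phi_w\mid V)\in e^m\cV^\times.
\end{equation}

\subsection{} Fix $y\in E[\Gamma_K]$ acting as $1$ on $V$ and as $0$ on $\epsilon$. If $V\simeq V^c$ we take $y=cyc$. Every derivation from $\epsilon$ to $V_t$ differs by a unique inner derivation from one which vanishes on $y$. Let $\partial$ be the universal derivation vanishing on $y$, and $\cM$ its module of values, over the ring $\cV[t]/t^{2b+2}$. This module is finitely generated, because $\partial$ kills a power of the ideal $\prod^*J_i$ in the proof of Lemma \ref{deriv}.

\begin{prop}\label{fitting}
For suitable $a$, the Fitting ideal of $\cM$ contains an element of order $b+j$ in $t$, with leading coefficient in $e^{m-b-j}\cV^\times$.
\end{prop}

\begin{proof}
Since $\phi_w$ and $\sigma_w$ commute,
\begin{equation}\label{local}
(V_t(\phi_w)-1)\partial(\sigma_w)=(\exp(t\nu(\sigma_w))-1)\partial(\phi_w).
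\end{equation}
For $w\mid q_0$ this gives $\partial(\sigma_w)\in W\otimes t\cM$. Let $\mathbf x,\mathbf y\in W^{2b}\otimes\cM$ be the vectors formed by the $\partial(\sigma_w)$, respectively the $\partial(\phi_w)$, for the other places $w$.

By Lemma \ref{deriv}(1), the subspace of $\Hom(\cM,E)$ on which $\mathbf x$ vanishes is $B$. Choose a retraction onto $B$, and lift it to $\mathbf u\in B\otimes\cM$. The $m+b$ coordinates of $\mathbf x$ and $\mathbf u$ generate $\cM$. Modulo the maximal ideal we have $\mathbf y=Y\mathbf x+L\mathbf u$, for a matrix $Y$ over $E$ which does not depend on $a$. Lift this to an equality in $\cM$ and substitute it in \eqref{local}. This gives $m$ relations. Lemma \ref{deriv}(2), applied to $\cM/t\cM$, gives $b$ more. We lift the entries of the resulting square matrix to $\cV[t]$. It has the form
\[
\begin{pmatrix}e\cE+t(\cS+aY')&-at\,\cS L\\ L'\cS&t*\end{pmatrix}
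+\begin{pmatrix}\mathfrak m\cdot(e,t)&t\,\mathfrak m\\ \mathfrak m&0\end{pmatrix},
\]
where $\mathfrak m$ is generated by $t$ and the maximal ideal of $\cV$. The matrix $Y'$ over $E$ collects $-\cS Y$ and the limits of the values $\sum_{k\geq1}\nu_{q_k}(\phi_w)$. It does not depend on $a$.

The determinant is $t^bD(t)$ for a polynomial $D$. Substitute $t=es$, and extract powers of $e$ from the first $m$ rows and the last $b$ columns. We find $D(es)=e^{m-b}D_1(s)$, where $D_1\in\cV[s]$ reduces to
\[
\det\begin{pmatrix}\cE+s(\cS+aY')&-a\cS L\\L'\cS&0\end{pmatrix}.
\]
After division by $a^b$ this is a polynomial in $a$ and $s$, whose value at $a=0$ is $P(s)$. By Lemma \ref{choice}, its coefficient of $s^j$ is non zero for all but finitely many $a$. For such $a$, the coefficient of $t^j$ in $D$ lies in $e^{m-b-j}\cV^\times$.

It remains to arrange that $t^j$ divides $D$, so we may assume $V\simeq V^c$. Conjugation by $c$ induces an involution of $\cM$ which is semilinear for $t\mapsto-t$. Let $c$ act on $W^{2b}$ by $(w_1,w_2)\mapsto(cw_2,cw_1)$ in each block. Then $\mathbf x$ and $\mathbf y$ are invariant, and we may choose $\mathbf u$ invariant and $Y$ equivariant. The displayed blocks $e\cE+t(\cS+aY')$, $t\cS L$ and $L'\cS$ are equivariant. Averaging, we may therefore assume that the whole relation matrix is equivariant, and still of the above form.

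Divide its last $b$ columns by $t$ and put $t=0$. The resulting matrix maps $(W^{2b})^\pm\oplus B^\mp$ to $(W^{2b})^\pm\oplus(B'^\pm)^*$. So it has corank at least $j$ over the fraction field of $\cV$, and $t^j$ divides $D$.
\end{proof}

\subsection{The Hecke algebra} Let $\mathcal P_i$ consist of the representations $(V\otimes\xi)\oplus1\oplus\epsilon$, for all $\xi$, together with the $r(\Theta')$ which are residually isomorphic to them up to semisimplification, for $\Theta'$ meeting some $M_\xi$ with $\xi\neq1$. Let $\T_i$ be generated by $\Lambda_i$ and the unramified Hecke operators. Projection to the first set of representations gives $\lambda:\T_i\to\Lambda_i$. By Chebotarev's theorem we are in the setting of \ref{setup}, with $x$ given by $\lambda$ and the augmentation. As $\cV[[t]]$ is henselian, $\lambda$ extends to $A\to\cV[[t]]$.

Let $I\subset\T$ be generated by the values of $T-\lambda\circ T$. By bounded generation it is finitely generated, and it is the ultraproduct of the corresponding ideals of the $\T_i$. Let $\mathfrak c\subset\cV[[t]]$ be the ideal generated by $\lambda(\mathrm{Ann}_\T I)$. By flatness, $\mathfrak c$ is also generated by $\lambda(\mathrm{Ann}_A\,IA)$.

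\begin{prop}\label{congr}
The ideal $\mathfrak c$ contains a series with leading coefficient in $e^{m-b-j}\cV^\times$.
\end{prop}

\begin{proof}
Let $\xi_w\in A$ be the image of $[\nu(\sigma_w)]$, and put $s_w=a_{11}(\sigma_w)+a_{\epsilon\epsilon}(\sigma_w)$. By \ref{levels} we have in $\cR$
\begin{equation}\label{quad}
(\sigma_w-1)(\sigma_w-\xi_w)=0,\qquad T(\sigma_w)=n\xi_w+2.
\end{equation}
Since $\lambda\circ T$ is the trace of $V_t\oplus1\oplus\epsilon$, the map $\lambda$ kills $\mathfrak r$ and takes the diagonal blocks to these three representations, up to conjugation \cite[Proposition 1.5.1]{BC}. Put
\[
\eta_0=\prod_w(\xi_w-1)(s_w-1-\xi_w)(s_w-2\xi_w).
\]
Then $\lambda(\eta_0)$ is a unit times a power of $t$.

\emph{Step 1: the Fitting ideal of $\cA_{V\epsilon}$.} By \ref{setup}(1), Lemma \ref{deriv}(1) and the vanishing of $H^1_g(K,E(-1))$,
\begin{equation}\label{gen}
\cA_{1\epsilon}=\cA_{1V}\cA_{V\epsilon}+\sum_wA\,a_{1\epsilon}(\sigma_w).
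\end{equation}
The $(1,\epsilon)$ entry of \eqref{quad} gives $(s_w-1-\xi_w)a_{1\epsilon}(\sigma_w)\in\cA_{1V}\cA_{V\epsilon}$. Hence
\[
\eta_0\cA_{V1}\cA_{1\epsilon}\subset\mathfrak r\cA_{V\epsilon}.
\]
Let $\mathcal N=\cA_{V\epsilon}\otimes_\lambda\cV[[t]]$, and let $\mathcal N'$ be the submodule generated by $\cA_{V1}\cA_{1\epsilon}$. Then $\mathcal N'$ is finitely generated and killed by a power of $t$. The block $a_{V\epsilon}$ gives a derivation from $\epsilon$ to $V_t$ with values in $\mathcal N/\mathcal N'$. By \ref{setup}(1), the induced map from $\cM$ to $\mathcal N/(\mathcal N'+t^{2b+2}\mathcal N)$ is onto. By Proposition \ref{fitting}, $\Fitt(\mathcal N)$ contains a series with the required leading coefficient. This ideal is generated by $\lambda(\Fitt_A\cA_{V\epsilon})$.

\emph{Step 2: $\eta_0\Fitt_A(\cA_{V\epsilon})$ kills $I$.} Let $\eta_1$ lie in this Fitting ideal, so that $\eta_1\cA_{V\epsilon}=0$. As $A$ is reduced, it suffices to show that every prime $\mathfrak P$ not containing $\eta_0\eta_1$ contains $I$.

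Such a prime contains $\mathfrak r$. Over $A/\mathfrak P$ we thus have the representation $\rho$ and a two-dimensional pseudocharacter. The latter is the trace of a homomorphism from $\cD$ to the faithful quotient of the block of $\cR$ indexed by $1,\epsilon$. This quotient embeds in the $2\times2$ matrices over the fraction field. By \eqref{quad}, $s_w$ is one of $2$, $1+\xi_w$, $2\xi_w$. Since $\eta_0\notin\mathfrak P$, we have $s_w=2$ and $\xi_w\neq1$. So $\sigma_w$ acts as $1$ in this block, and as the scalar $\xi_w$ on $\rho$.

By \eqref{gen} the image of $\cA_{1\epsilon}$ in the faithful quotient is zero. Hence $a_{11}$ and $a_{\epsilon\epsilon}$ are characters modulo $\mathfrak P$, trivial on the $\sigma_w$. Lemma \ref{rigid}, applied to the three diagonal blocks, gives $T\equiv\lambda\circ T\bmod\mathfrak P$.
\end{proof}

\subsection{End of the proof of Theorem \ref{noncentral}} Let $\eta=(\eta_i)\in\mathrm{Ann}_\T I$. For almost all $i$, the element $\eta_i$ vanishes at all members of $\mathcal P_i$ other than the $(V\otimes\xi)\oplus1\oplus\epsilon$. Lift it to a Hecke operator which also kills the forms with a different residual representation. For $\xi\neq1$ this operator acts on $M_\xi$ as $\xi(\lambda(\eta_i))$ times the projector of Proposition \ref{kernel}(2). Therefore
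\[
\cL\,\eta_i=\lambda(\eta_i)\,\cK\qquad\text{on every }M_\xi\text{ with }\xi\neq1.
\]
Take the matrix coefficient given by Proposition \ref{kernel}(3). The difference of the two sides is killed by the augmentation ideal, so it vanishes in the domain $\bar\cV[[t]]$. There the coefficient of $\cK$ is a unit. We conclude that
\[
\mathfrak c\subset\cL\,\bar\cV[[t]].
\]
By \eqref{Lzero}, the leading coefficient of every non zero element of $\mathfrak c$ is divisible by $e^m$. Since $b>0$, this contradicts Proposition \ref{congr}.\qed

\section{The central Selmer group}

\subsection{} Assume that $H^1_f(K,V)=0$. For each $i$ choose one prime $q$ adapted to $g\gamma$, and use the level of type I. We take the uniformiser in $U_\q$ to correspond to $\phi_\q$. By Lemma \ref{element}, $E_\q$ has bounded valuation.

Let $\mathbf H_i$ be the polynomial $\Oo$-algebra on $U_\q$ and the unramified Hecke operators. Let $x_i:\mathbf H_i\to\Oo$ send $U_\q$ to $1$, and the other operators to their eigenvalues on $\Theta$.

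\begin{prop}\label{endoscopic}
For infinitely many $i$ there are $\eta_i\in\mathbf H_i$, with $x_i(\eta_i)$ of bounded valuation, having the following property. If $\xi\neq1$ and $V$ is not a constituent of $r(\Theta')$, then $\eta_i$ kills $\Theta'\cap M_\xi$.
\end{prop}

\begin{proof}
Each $\Theta'$ in the statement gives a character of $\mathbf H_i$. Those characters which are not residually equal to $x_i$ are killed by an element on which $x_i$ is a unit. Let $\mathcal P_i$ be the family of the remaining $r(\Theta')$, and $\T_i$ the corresponding quotient of $\mathbf H_i$.

Suppose that the proposition fails. Then $x_i$ induces maps $\T_i\to\Oo/p^{k_i}$ with $k_i\to\infty$. These give $x:\T\to\Oo$, and we are in the setting of \ref{setup}.

Let $\partial$ be an $E$-valued derivation from $1$ or $\epsilon$ to $V$. As $\phi_w$ and $\sigma_w$ commute, $(V(\phi_w)-1)\partial(\sigma_w)=0$, so $\partial(\sigma_w)=0$. By Lemma \ref{deriv}(1), our assumption and Theorem \ref{noncentral}, $\partial$ is inner. By \ref{setup}(1) and Nakayama's lemma,
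\[
\cA_{V1}=\cA_{V\epsilon}\cA_{\epsilon1},\qquad\cA_{V\epsilon}=\cA_{V1}\cA_{1\epsilon}.
\]
Since $\cA_{1\epsilon}\cA_{\epsilon1}$ is a proper ideal, both modules vanish. Thus $\mathfrak r=0$, and $\rho$ is a representation over $A$.

By \ref{levels}, the relation $(\phi_\q-U_\q)(\sigma_\q-1)=0$ holds in $\cR$. The matrix $\rho(\phi_\q)-U_\q$ reduces to $V(g\gamma)-1$, which is invertible. So $\rho(\sigma_\q)=1$, and also $\rho(\sigma_{\bar\q})=1$ because $\tr\rho$ is polarised. By Lemma \ref{rigid}, $\tr\rho=\tr V$.

Hence $T-\tr V$ is a pseudocharacter of dimension two over $A$. By faithful flatness the same holds over the local ring of $\T$ at $\ker x$. By bounded generation, this property is expressed by boundedly many equations in $\T_i$. So some $\eta\in\T$ with $x(\eta)\neq0$ kills all these equations. For almost all $i$ there is $r\in\mathcal P_i$ at which $\eta_i$ is non zero. For this $r$, the function $\tr r-\tr V$ is a pseudocharacter, hence the trace of a representation \cite{Tay}. So $V$ is a constituent of $r$, contrary to the definition of $\mathcal P_i$.
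\end{proof}

\subsection{Proof of Theorem \ref{main}} Suppose that $L(\Pi,\frac12)=0$ and $H^1_f(K,V)=0$. Take $\eta_i$ as in Proposition \ref{endoscopic}. The forms $\varphi_i=P_\q(U_\q)\varphi$ are bounded and invariant under $\Delta$. Since $M$ is free over $\Lambda$, we can write
\[
\varphi_i=\sum_{\delta\in\Delta}\delta\varphi_i'
\]
with $\varphi_i'$ bounded.

Decompose $\eta_i\varphi'_i$ according to the characters of $\Delta$. Its components with $\xi\neq1$ lie in representations $\Theta'$ for which $r(\Theta')$ contains $V$. By Proposition \ref{vanish} they are killed by $\ell$. Its component with $\xi=1$ is $p^{-i}\eta_i\varphi_i$. By Proposition \ref{period},
\[
\ell(\eta_i\varphi_i')=p^{-i}\ell(\eta_i\varphi_i)=p^{-i}x_i(\eta_i)E_\q\,\ell(\varphi).
\]
The left hand side is bounded, because $U_1(Q)$ contains $U^S\cap H$. The valuation of the right hand side tends to $-\infty$. This is a contradiction.\qed

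\subsection{Proof of Corollary \ref{hilb}} The symmetric powers of $f$ are automorphic by \cite{NT2}. Let $\Pi$ be the base change to $K$ of the $(2m-1)$-st one, twisted by $\omega$. As $f$ is not CM, the Zariski closure of the image of $\Gamma_{K(\mu_{p^\infty})}$ on $V(f)$ contains $SL_2$. So $\Pi$ is cuspidal and condition (2) holds. If $f$ has weight $k_v$ at $v$, the $a_{v,j}$ are the numbers $\pm(2l-1)(k_v-1)/2$ for $1\leq l\leq m$. Hence condition (1) holds when $k_v\geq4$, and condition (3) holds because $r_v=m=n/2$.\qed

\end{document}
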